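\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathsf D}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{\bf A Sharp Isoperimetric Inequality between Two Fractional Perimeters in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there is $n_0$ such that, for any $n\ge n_0$, any $0<s<t\le1$, and any set $E\subset\R^n$ of finite positive measure,
$$
\left[\frac{P_s(E)}{P_s(B_1)}\right]^{\frac1{n-s}}\le\left[\frac{P_t(E)}{P_t(B_1)}\right]^{\frac1{n-t}},
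$$
where $P_s$ is the fractional $s$-perimeter, $P_1$ is the classical perimeter, and $B_1$ is the unit ball. Balls are the only extremal sets. The case $t=1$ is Maz'ya's problem, and the general case confirms a conjecture of Alberti, Cozzi, Massaccesi and Mirmina in all but finitely many dimensions. We show in fact that the fractional isoperimetric deficit increases with the order. The proof has three parts: a relaxation of the derivative in the order, a second variation argument giving radial symmetry, and an asymptotic analysis of radial minimizers.
\end{abstract}

\tableofcontents

\section{Introduction}

By the classical isoperimetric inequality, balls minimize the distributional perimeter $P_1$ among subsets of $\R^n$ of given measure. For $s\in(0,1)$, they are also the only minimizers of the \emph{fractional $s$-perimeter}
$$
P_s(E):=\int_E\int_{\R^n\setminus E}\frac{dx\,dy}{|x-y|^{n+s}}
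$$
(see \cite{fs}). Thus, if $E^*$ is a ball with $|E^*|=|E|$, the \emph{deficit}
$$
\delta_s(E):=\frac{P_s(E)}{P_s(E^*)}-1,\qquad s\in(0,1],
$$
is nonnegative and vanishes only for balls.

Maz'ya \cite[Problem 1]{m} asked for the best constant in $P_s(E)\le C[P_1(E)]^{(n-s)/(n-1)}$. In the plane, Lin et al.\ \cite{lyyyz} and Frank and Ivanisvili \cite{fi} showed that disks are extremal. Frank et al.\ \cite{all} solved the problem in all dimensions by proving that $\delta_s\le c_{n,s}\delta_1$ with $c_{n,s}<1$. See also Fan, Li and Zhang \cite{flz}, whose preprint has one version for $n=3$ and one for all $n$.

These results form the endpoint $t=1$ of a conjecture of Alberti et al.\ \cite{acmm}: balls should maximize $P_s$ at fixed $P_t$ whenever $s<t$. For $t<1$, maximizers exist by Di Castro et al.\ \cite{dnrv}, and the conjecture was verified for nearly spherical sets in \cite{acmm}. It is listed as open in \cite{fi,flz}. We prove it, for all pairs of orders and all measurable sets, in every sufficiently large dimension.

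\begin{theorem}\label{thm:main}
There exists an absolute constant $n_0$ with the following property. Let $n\ge n_0$, $0<s<t\le1$, and let $E\subset\R^n$ be measurable with $0<|E|<\infty$ and $P_t(E)<\infty$. Then
\begin{equation}\label{eq:def}
\delta_s(E)\le\delta_t(E),
\end{equation}
and consequently
\begin{equation}\label{eq:main}
P_s(E)\le P_s(B_1)\left[\frac{P_t(E)}{P_t(B_1)}\right]^{\frac{n-s}{n-t}}.
\end{equation}
Equality holds in either inequality if and only if $E$ is a ball up to a null set.
\end{theorem}

The constant in \eqref{eq:main} is explicit. With $\omega_n:=|B_1|$, one has $P_1(B_1)=n\omega_n$ and (see \cite[Remark 2.2]{all})
\begin{equation}\label{eq:ball}
P_s(B_1)=n\omega_n\frac{2^{1-s}\pi^{\frac{n-1}2}\Gamma(\frac{3-s}2)}{s(1-s)\Gamma(\frac{n+2-s}2)}.
\end{equation}

\begin{remark}\label{rem}
(i) Let $n\ge n_0$, $t<1$ and $q:=\frac{n-s}{n-t}$. Applying Minkowski's inequality and \eqref{eq:main} to level sets gives, for $u\in W^{t,1}(\R^n)$,
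$$
\left[\iint\frac{|u(x)-u(y)|^q}{|x-y|^{n+s}}\,dx\,dy\right]^{\frac1q}\le\frac{[2P_s(B_1)]^{1/q}}{2P_t(B_1)}\iint\frac{|u(x)-u(y)|}{|x-y|^{n+t}}\,dx\,dy,
$$
with equality for $u=\one_{B_1}$.

(ii) No factor smaller than $1$ and independent of $n$ can be inserted on the right of \eqref{eq:def}. Indeed, fix $r\in(0,1)$ and let $E:=B_R\setminus B_r$ with $R^n=1+r^n$. The interaction between $B_r$ and $\R^n\setminus B_R$ is at most $n\omega_n^2r^n(1-r)^{-s}/s$. By \eqref{eq:ball}, $r^{-n}\delta_s(E)\to1+r^{-s}$ as $n\to\infty$, and $r$ may be close to $1$.
\end{remark}

The proof of Theorem \ref{thm:main} shows that the derivative of $\delta_\sigma(E)$ in $\sigma$ is nonnegative. This derivative has a kernel that changes sign, so rearrangement does not apply.

First, we extend $\one_E$ harmonically to hyperbolic space. A gradient estimate which is an equality for balls bounds the derivative from below by a relaxed functional $\F_n$, which involves no small scales (Proposition \ref{prop:relax}). Pairing a sharp gradient estimate with a concave function of the extension follows the semigroup method of Bakry and Ledoux \cite{bl}.

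Second, we show that penalized minimizers of $\F_n$ are radial (Proposition \ref{prop:sym}). For this we sum the second variations along the conformal vector fields of the spheres about the barycenter. Such test fields go back to Lawson and Simons \cite{ls}, and the centering is in the spirit of Hersch \cite{h}.

Third, we let $n\to\infty$. The radial problem becomes a problem on $(\R,e^x\,dx)$, which we solve by the triangle inequality (Proposition \ref{prop:1d}). Minimizers are therefore balls, apart from holes far from the boundary. Such holes are almost optimal by Remark \ref{rem}(ii), and a separate comparison excludes them.

Section \ref{sec:2} contains the first two steps. In Section \ref{sec:3}, we state the sharp inequality for $\F_n$, deduce Theorem \ref{thm:main}, and carry out the third step.

High dimension is used to replace several functions by their Gaussian limits, for which the required strict inequalities can be checked by hand. The argument uses compactness and gives no numerical value of $n_0$. It does not settle the conjecture for $n<n_0$.

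We end with some notation. Throughout, $n$ is large and $B_r:=B(\mathbf 0,r)$. The order is denoted by $\sigma$, and
$$
p:=\frac{1-\sigma}2,\qquad \D:=2\Gamma(1+p)\frac{\partial}{\partial\sigma}.
$$
Positive constants $C,c$ are independent of $n$, $\sigma$ and the function considered, whereas $C_*$ may depend on them. Terms $o(1)$ tend to $0$ as $n\to\infty$, uniformly in $\sigma$. We write $\mathsf Z$ for a standard normal variable, $\varphi$ for its density, and $\mathsf N$ for its distribution function. Finally, $\gamma$ is Euler's constant and $\psi:=\Gamma'/\Gamma$, so that $-\gamma\le\psi(1+p)\le0.04$.

\section{From Fractional Perimeters to a Relaxed Functional}\label{sec:2}

In Subsection \ref{sec:21} we collect properties of the extension. In Subsection \ref{sec:22} we construct $\F_n$, and in Subsection \ref{sec:23} we reduce its minimization to radial functions.

\subsection{The Hyperbolic Extension}\label{sec:21}

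Let $\mathcal A$ be the set of measurable $f:\R^n\to[0,1]$ with $0<\|f\|_1<\infty$. For $y>0$, let $T_y$ be the probability density proportional to $(|x|^2+y^2)^{-n}$. It is the law of $yW$, where $W$ is a standard Gaussian vector divided by an independent chi variable $\chi_n$ with $n$ degrees of freedom. Let $\widetilde W$ be the sum of two independent copies of $W$. As $n\to\infty$, we have $\sqrt nW_1\to\mathsf Z$ and $|\widetilde W|\to\sqrt2$ in law. Moreover, every fixed moment of $\sqrt nW_1$, $\sqrt n(|W|^2-1)$ and $|\widetilde W|^{\pm1}$ stays bounded. For a unit vector $e$ and $j\in\{1,2\}$, differentiation gives
\begin{equation}\label{eq:dT}
|\partial_e^jT_y(x)|\le C(\sqrt n/y)^j(1+\sqrt n|x\cdot e|/y)^jT_y(x).
\end{equation}

For $f\in\mathcal A$, the function $U(x,y):=T_y*f(x)$ is the harmonic extension of $f$ to the hyperbolic upper half-space, so $y^2\Delta U=(n-1)y\partial_yU$. If $y>y'$, then $T_y=Q*T_{y'}$ for a symmetric probability measure $Q$, namely the harmonic measure of the region above height $y'$. Let
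$$
S(z):=(1+z^2/n)^{-\frac{n+1}2},\qquad F(z):=\gamma_n\int_{-\infty}^zS,
$$
where $\gamma_n\to(2\pi)^{-1/2}$ is determined by $F(\infty)=1$. We parametrize values $u\in(0,1)$, in particular those of $U$, by
$$
u=F(z),\qquad z=\sqrt n\sinh d,\qquad I(u):=\frac{du}{dd}=\gamma_n\sqrt n\cosh^{-n}d.
$$
Since $I'(u)=-n\tanh d$, the function $I$ is concave. The next lemma is a form of the Schwarz lemma for hyperbolic harmonic functions (compare \cite{b}).

\begin{lemma}\label{lem:schwarz}
For any $f\in\mathcal A$, one has $y|\nabla U|\le I(U)$, that is, $d$ is $1$-Lipschitz in the hyperbolic metric. If $f=\one_{B_r}$, then equality holds and $\sinh d=(r^2-|x|^2-y^2)/(2ry)$.
\end{lemma}

\begin{proof}
Move the given point to the center of the ball model. There, $U$ is the mean of $f$ over $\mathbb S^n$, and its gradient is a fixed multiple of the first moment of $f$. At given mean, the length of this moment is largest for indicators of caps. The extension of a cap depends only on the signed distance $d$ to the hyperplane spanned by its boundary. It solves $U''+n\tanh d\,U'=0$, and hence equals $F(\sqrt n\sinh d)$. The last assertion is the formula for the signed distance to a hemisphere.
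\end{proof}

From now on, let
$$
y_1:=2/\sqrt n,\qquad T^v:=T_{y_1\sqrt v},\qquad U_v:=T^v*f .
$$
The hyperbolic distance $\ell$ between $(x,y_1)$ and $(x',y_1)$ satisfies $e^\ell\le(1+|x-x'|/y_1)^2$. Also, $\sinh(a+\ell)\le e^\ell\sinh a+\sinh\ell$ for $a\ge0$. Thus, if $\hat z$ is any of $z_+$, $z_-$ and $|z|$ at height $y_1$, Lemma \ref{lem:schwarz} gives
\begin{equation}\label{eq:lip}
\frac{1+\hat z(x')}{1+\hat z(x)}\le1+\sqrt n(e^\ell-1)\le(1+n|x-x'|)^2.
\end{equation}

Let $\Lambda:=-4\Delta/n^2$ on $\R^n$. Lieb's sharp Hardy--Littlewood--Sobolev inequality \cite{l} states that
$$
\langle g,(-\Delta)^{-j}g\rangle\le\frac{\Gamma(n/2-j)}{\Gamma(n/2+j)}|\mathbb S^n|^{-2j/n}\|g\|_{2n/(n+2j)}^2,\qquad0<j<n/2.
$$
Hence, for fixed $j$ and large $n$,
\begin{equation}\label{eq:hls}
\langle g,\Lambda^{-j}g\rangle\le2\omega_n^{-2j/n}\|g\|^2_{2n/(n+2j)}.
\end{equation}
The Fourier transform of $T_y$ is $\Theta(y|\xi|)$, where $\Theta(r):=\E\exp(-r^2/(2\chi_n^2))\le\min\{1,2n/r^2\}$. Taking $j=1$ in \eqref{eq:hls}, we obtain
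\begin{equation}\label{eq:L2}
\|U_v\|_2^2\le4\omega_n/v\qquad\text{if }\|f\|_1\le\omega_n.
\end{equation}

\subsection{The Relaxed Functional}\label{sec:22}

We first introduce the limits of the functions that will define $\F_n$. For $\sigma\in[0,1]$ and $v>0$, let
\begin{align*}
h_p(v)&:=v^p[2+\sigma(\psi(1+p)-\log v)]=\D\left[\frac{\sigma v^p}{\Gamma(1+p)}\right],\\
k(v)&:=v^{-1/2}h_p'(v)=-v^{p-\frac32}[1-4p+p\sigma(\log v-\psi(1+p))].
\end{align*}
For $v\in(0,1]$, we also use the variable $b:=v/(2-v)$, and we set
$$
M_p(v):=\frac{h_p(v)}{\sqrt{2-v}}-\frac12\int_0^v\frac{h_p(w)\,dw}{(2-w)^{3/2}},\qquad\varkappa:=M_p(1),
$$
\begin{equation}\label{eq:W}
\W(z):=\varkappa e^{-z^2/2}+\frac{z^2}2\int_0^1M_p\,e^{-bz^2/2}\,db.
\end{equation}
These functions are continuous in $p\in[0,\frac12]$. For $p>0$, integration by parts gives
\begin{equation}\label{eq:W2}
\W(z)=\int_0^1\frac{h_p'(v)}{\sqrt{2-v}}e^{-bz^2/2}\,dv=\int_0^1k(v)\sqrt b\,e^{-bz^2/2}\,dv.
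\end{equation}

\begin{lemma}\label{lem:num}
Let $\sigma\in[0,1]$.
\begin{itemize}
\item[\rm(i)] With $l:=\log\frac1v$, one has $M_p(v)\ge(0.78+\frac12\log\frac1b)e^{-p[l+2\log(1+l/1.42)]}$. In particular, $\varkappa\ge0.78$.
\item[\rm(ii)] Let $\nu$ be a positive measure on $(1,\infty)$ such that $v^{1/2}\nu$ is finite and $\log v$ has mean at most $1.26$ with respect to it. Then $-\int v^{3/2}k\,d\nu\le e^{-0.9p-6p^2}\int d\nu$.
\item[\rm(iii)] The function $A(\lambda):=\int_1^\infty vk(v)e^{-(v-1)\lambda}\,dv$ satisfies $\varkappa+A(\lambda)\ge0.02$ for $\lambda\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
The ratio $h_p/h_0=e^{-pl}[2+\sigma\psi(1+p)+\sigma l]/(2-\gamma+l)$ is nondecreasing in $v\in(0,1]$. Hence $M_p\ge(h_p/h_0)M_0$. By Bernoulli's inequality, $h_p/h_0\ge e^{-pl}(1+l/1.42)^{-2p}$. Moreover,
$$
M_0(1)=\frac{2-\gamma-2\log(4-2\sqrt2)}{\sqrt2}=0.782\ldots,\qquad M_0(v)-M_0(1)=\int_v^1\frac{dw}{w\sqrt{2-w}}\ge\frac12\log\frac1b.
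$$
This proves (i).

The mean of $\log v$ with respect to $v^p\nu$ equals $\partial_p\log\int v^p\,d\nu$ and is nondecreasing in $p$. Since $1.26+\gamma\le1.84$, the left side in (ii) is at most $e^{1.26p}(1-2.16p-3.68p^2)_+\int d\nu$. Now (ii) follows from $(1-x)_+\le e^{-x-x^2/2}$ for $x\ge0$.

Taking $d\nu=v^{-1/2}e^{1-v}dv$ in (ii) gives $-A(1)\le e\sqrt\pi\operatorname{erfc}(1)<0.76$. If $\sigma=0$, then $k>0$. Otherwise there is $v_0\ge1$ such that $k\ge0$ on $(1,v_0)$ and $k\le0$ on $(v_0,\infty)$. Then $A(\lambda)\ge e^{-(v_0-1)(\lambda-1)}A(1)\ge-0.76$, which proves (iii).
\end{proof}

We return to finite $n$ and $\sigma\in(0,1)$. Define
$$
\theta_n:=\frac{\E|\widetilde W|^\sigma\,\Gamma(1+\frac n2)}{n^{\sigma/2}\Gamma(1+\frac{n-\sigma}2)},\qquad\alpha:=\frac{\sigma}{\Gamma(p)\theta_n},\qquad\mu:=\frac{(1-\sigma)(n-1-\sigma)}n.
$$
As a function of $\sigma$, $\theta_n\to1$ in $C^1[0,1]$. Let
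$$
\mathcal L:=\Big(1+\frac{z^2}n\Big)\partial_z^2-\frac{n-3}nz\partial_z.
$$
Since $\mathcal Lz^2\le0$ for $|z|\ge2$, the operator $\mu-\mathcal L$ satisfies the maximum principle for bounded functions, on $\R$ and on half-lines. It is therefore invertible on bounded continuous functions, with inverse of norm $1/\mu$. Let $X$ be the bounded solution of $(\mu-\mathcal L)X=\mu S$. It is even, and $0\le X\le1$. Set
$$
\W_n:=\D\left[\frac{2(n-2\sigma)\alpha}{n\mu}X\right],\qquad k_n(v):=\frac1v\D\left[\alpha\big(v^{-\frac\sigma2}-v^{\frac{\sigma-n}2}\big)\right],\qquad\bar k_n(v):=-\int_v^\infty k_n.
$$
Define $\Psi_n$ on $[0,1]$ by $\Psi_n(0)=\Psi_n(1)=0$ and $-\Psi_n''(F(z))=2\W_n(z)/S(z)$. It is symmetric about $\frac12$, and
\begin{equation}\label{eq:psi'}
\Psi_n'(F(-z))=2\gamma_n\int_0^z\W_n.
\end{equation}
The \emph{relaxed functional} is
\begin{align*}
\F_n(f)&:=\int_{\R^n}\Psi_n(U_1)\,dx+\int_1^\infty k_n(v)\int_{\R^n}U_v(1-U_v)\,dx\,dv\\
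&\phantom{:}=\int_{\R^n}\Psi_n(U_1)\,dx-\bar k_n(1)\|f\|_1-\int_1^\infty k_n(v)\|U_v\|_2^2\,dv.
\end{align*}

\begin{proposition}\label{prop:relax}
Let $n$ be large, $\sigma\in(0,1)$, and let $E$ be a bounded open set with smooth boundary. Then
$$
\frac{2\omega_n}{\sqrt\pi}\,\D\left[\frac{P_\sigma(E)}{P_\sigma(B_1)}\right]\ge\F_n(\one_E),
$$
with equality for balls. In particular,
\begin{equation}\label{eq:Fball}
\F_n(\one_{B_r})=4\pi^{-1/2}\Gamma(1+p)\,\omega_nr^{n-\sigma}\log(1/r).
\end{equation}
\end{proposition}

For the proof we need the following estimates, which show in particular that $\Psi_n$ is concave and nonnegative.

\begin{lemma}\label{lem:W}
As $n\to\infty$, $\W_n-\W\to0$ locally uniformly in $z$ and uniformly in $\sigma$. For large $n$,
\begin{equation}\label{eq:Wb}
\frac c{1+|z|}\le\W_n(z)\le C\log(2+|z|),\qquad\frac{\W_n(z')}{\W_n(z)}\le C\max\left\{\frac{1+|z|}{1+|z'|},\frac{1+|z'|}{1+|z|}\right\}.
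\end{equation}
Moreover, $k_n(v)=k(v)+o(1)$ for each $v>1$, $\bar k_n(1)=2-2p\psi(1+p)+o(1)$, and
\begin{equation}\label{eq:kb}
|k_n(v)|\le C/v,\qquad\bar k_n(v)\ge v^{-1/2}\qquad(v\ge1).
\end{equation}
\end{lemma}

\begin{proof}
The assertions on $k_n$ and $\bar k_n$ follow by differentiating the definitions. Indeed, $\alpha\le C\sigma$, and
$$
\bar k_n(v)=2\theta_n^{-1}v^{-\sigma/2}[1-p\psi(1+p)+p\log v+o(1)]+O(1/(nv)).
$$

The function $Y:=-\partial_\mu X$ solves $(\mu-\mathcal L)Y=X-S$. We have
$$
\W_n=a_1X+a_2Y,\qquad a_1=2+\sigma\psi(1+p)+o(1),\qquad0\le a_2=2\sigma+o(1).
$$
Let $\varrho:=(1+z^2/n)^{-(n-1)/2}$ and $\varrho_1:=(1+z^2/n)\varrho$, so that $\mathcal LZ=\varrho^{-1}(\varrho_1Z')'$. If $Z$ and $\mathcal LZ$ are bounded, then $\varrho_1Z'$ has a limit at infinity, which must be $0$. Thus
\begin{equation}\label{eq:Z}
\varrho_1(z)Z'(z)=-\int_z^\infty\varrho\,\mathcal LZ,\qquad\text{and also}\qquad\int_z^\infty\varrho\le\frac{C\varrho_1(z)}{1+z}\quad(z\ge0).
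\end{equation}
It follows that $|X'|+|Y'|\le C/(1+|z|)$, $\int\varrho X=\int\varrho S$ and $\int\varrho Y=0$. Hence $|\W_n|\le C\log(2+|z|)$.

Along any sequence with $n\to\infty$ and $\sigma$ convergent, $(X,Y)$ subconverges locally uniformly. The limit satisfies the same equations and integral conditions, now with $\mathcal L=\partial_z^2-z\partial_z$, $S=\varrho=e^{-z^2/2}$ and $\mu=2p$. This system has at most one solution with bounded derivatives, as one sees by testing the equation for a difference against that difference. By Mehler's formula, the solution is
$$
X=e^{-z^2/2}-\int_0^1v^p\,\partial_v\left[\frac{e^{-bz^2/2}}{\sqrt{2-v}}\right]dv,\qquad Y=-\tfrac12\partial_pX.
$$
Comparing with \eqref{eq:W2}, we obtain the convergence of $\W_n$. The limits of $X$ and $\W_n$ are positive, so both functions are uniformly positive on compact sets.

Next, $(\mu-\mathcal L)z^{\sigma-1}\le0$ for $z>0$. The maximum principle gives $X\ge c/z$ for $z\ge2$, and so $X\ge S$ for $z\ge z_0$, with an absolute $z_0$. On $[z_0,\infty)$, both $\W_n$ and $\W_n-cX$ are therefore supersolutions when $c$ is small. Hence $\W_n\ge cX$, and $z^{1-\sigma}\W_n$ is nondecreasing on $[z_0,\infty)$. Differentiating the equation for $X$ and using the maximum principle shows that $X'\le0$ on $(0,\infty)$. Since $-\mathcal L\W_n\le CX$ on $[z_0,\infty)$, \eqref{eq:Z} now gives
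$$
\W_n(z')\le\W_n(z)+CX(z)\log(z'/z)\qquad(z'\ge z\ge z_0).
$$
These facts imply \eqref{eq:Wb}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:relax}]
Let $f:=\one_E$ and $y=y_1\sqrt v$. Put $H(y):=\int U(1-U)\,dx=\E|E\setminus(E+y\widetilde W)|$. Polar coordinates and \eqref{eq:ball} give
\begin{equation}\label{eq:mellin}
\frac{2\omega_n}{\sqrt\pi}\frac{P_\sigma(E)}{P_\sigma(B_1)}=\alpha\int_0^\infty v^{-\sigma/2}H\,\frac{dv}v.
\end{equation}
Define $\Phi$ by
$$
\sigma(n-\sigma)\Phi(u)+u(1-u)=\frac{2I^2X}{n\mu S}=\frac{2\gamma_n^2}\mu X\cosh^{1-n}d.
$$
Then $\Phi(0)=\Phi(1)=0$. We have $I^2\partial_u^2=\partial_d^2+n\tanh d\,\partial_d$, and this operator maps $X\cosh^{1-n}d$ to $[n\mathcal LX-(n-1)X]\cosh^{1-n}d$. Since $n\mu=n-1-\sigma(n-\sigma)$, it follows that
$$
-\Phi''=\frac{2X}{n\mu S},\qquad-I^2\Phi''=\sigma(n-\sigma)\Phi+u(1-u).
$$
Let $N(y):=\int\Phi(U)\,dx$ and $D(y):=-\int\Phi''(U)[I(U)^2-y^2|\nabla U|^2]\,dx$. The equation for $U$ yields
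\begin{equation}\label{eq:ode}
(y\partial_y-\sigma)(y\partial_y-n+\sigma)N=D-H.
\end{equation}
To justify this, note that $y^j|\nabla^j\Phi(U)|\le C_*[U(1-U)]^{1-1/n}$ for $j\le2$. Furthermore, $U(1-U)\le C_*(1+\operatorname{dist}(x,\partial E)/y)^{-n}$, and $U\le C_*y^n(y+|x|)^{-2n}$ when $y+|x|$ is large. These bounds also show that $N$, $|yN'|$ and $D$ are at most $C_*y$.

Integrate \eqref{eq:ode} against $g\,dv/v$, where $g:=\min\{v^{-\sigma/2},v^{(\sigma-n)/2}\}$. On the left, only the boundary terms at $v=1$ survive. We obtain
$$
\int_0^\infty v^{-\frac\sigma2}H\frac{dv}v=2(n-2\sigma)N(y_1)+\int_1^\infty\big(v^{-\frac\sigma2}-v^{\frac{\sigma-n}2}\big)H\frac{dv}v+\int_0^\infty gD\frac{dv}v.
$$
Multiply by $\alpha$ and apply $\D$. This is allowed because $\partial_\sigma\Phi$ satisfies the same bounds as $\Phi$. The first two terms give $\F_n(f)$. In the last term, $I^2-y^2|\nabla U|^2$ is independent of $\sigma$, is nonnegative, and vanishes for balls. Its weight $2\alpha gX/(n\mu S)$ is nondecreasing in $\sigma$, because $\W_n>0$ and $g/(n-2\sigma)$ is nondecreasing in $\sigma$. Together with \eqref{eq:mellin}, this proves the proposition.
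\end{proof}

\subsection{Reduction to Radial Functions}\label{sec:23}

\begin{proposition}\label{prop:sym}
Let $n$ be large, $\sigma\in(0,1)$, $m\in(0,\omega_n]$ and $\varepsilon>0$. The functional
$$
\mathcal G(f):=\F_n(f)+\varepsilon\int|x|^2f
$$
has a minimizer $f$ in $\{f\in\mathcal A:\|f\|_1=m\}$, which is radial and compactly supported. Moreover, there is $\tau\in\R$ such that $f=1$ a.e.\ on $\{J_n<\tau\}$ and $f=0$ a.e.\ on $\{J_n>\tau\}$, where
\begin{equation}\label{eq:J}
J_n:=T^1*\Psi_n'(U_1)-\bar k_n(1)-2\int_1^\infty k_n(v)\,T^v*U_v\,dv+\varepsilon|x|^2.
\end{equation}
\end{proposition}

\begin{proof}
Since $k_n\in L^1(1,\infty)$ and $\Psi_n\ge0$, a minimizing sequence is tight. Along a weak-$*$ convergent subsequence, each $U_v$ converges pointwise and in $L^1$. Fatou's lemma then gives a minimizer $f$. Its barycenter is $\mathbf 0$, since $\F_n$ is translation invariant.

By \eqref{eq:psi'} and \eqref{eq:Wb}, $|\Psi_n'(U_1)|\le C(1+z^2)$, so $J_n$ is finite and continuous by \eqref{eq:lip}. For a bounded, compactly supported, admissible perturbation $g$, the concavity of $\Psi_n$ gives $\mathcal G(f+\eta g)\le\mathcal G(f)+\eta\int J_ng+O(\eta^2)$. This yields $\tau$. Since $\sup U_1<1$, the function $J_n-\varepsilon|x|^2$ is bounded below, so $f$ has compact support.

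It remains to show that $f$ is radial. Let
$$
L_{ij}:=x_i\partial_j-x_j\partial_i,\qquad Y_i:=\sum_jx_jL_{ij}=x_i\,x\cdot\nabla-|x|^2\partial_i.
$$
The fields $Y_i$ are tangent to the spheres about $\mathbf 0$. They satisfy $\operatorname{div}Y_i=(n-1)x_i$ and $\sum_iY_i^2=|x|^2\sum_{i<j}L_{ij}^2$. Compose $f$ with the flow of $Y_i$, and let $\Sigma$ denote the sum over $i$ of the second derivatives at time $0$. Differentiation under the integrals is justified because the first two derivatives of $U_v$ are at most $C_*U_v$.

The first derivative of the mass vanishes for each $i$, because $f$ is centered. Also, $\Sigma\int f=\Sigma\int|x|^2f=0$. The dilations needed to restore the mass are thus of second order, and their contributions cancel in the sum. Therefore
\begin{equation}\label{eq:stab}
\Sigma\F_n\ge0.
\end{equation}

We compute $\Sigma$ at a fixed height $y$. Write $T:=T_y$ and $\Omega_{ij}:=L_{ij}U$. Scalar products of antisymmetric arrays are sums over $i<j$. For $\Psi=\Psi_n$ or $\Psi(u)=u(1-u)$, integration by parts on spheres gives
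$$
\Sigma\int\Psi(U)=-\int\Psi''(U)\,\mathcal B,\qquad\mathcal B:=\Omega\cdot T*(|x|^2Lf)-\sum_i(T*Y_if)^2.
$$
The kernel $R:=(|x|^2+y^2)T/(2n-2)$ satisfies $\nabla R=-xT$. Hence
\begin{align*}
T*(x_jg)&=x_jT*g+\partial_jR*g,\\
T*(|x|^2g)&=(|x|^2-y^2)T*g+2(x\cdot\nabla+n-1)(R*g).
\end{align*}
Put $Z:=R*f$ and $\Xi:=LZ$. Then $(\operatorname{div}\Xi)_i:=\sum_j\partial_j\Xi_{ij}=x_i\Delta Z-\partial_i(x\cdot\nabla+n-2)Z$, so that
$$
\sum_i(Y_iU)^2=|x|^2|\Omega|^2,\qquad\sum_iY_iU\,(\operatorname{div}\Xi)_i=\Omega\cdot(x\cdot\nabla+n-2)\Xi.
$$
All the terms containing $x$ cancel, and we are left with
\begin{equation}\label{eq:B}
\mathcal B=-y^2|\Omega|^2+2\Omega\cdot\Xi-|\operatorname{div}\Xi|^2.
\end{equation}

From now on, $\Omega$ and $\Xi$ are taken at height $y_1$. Let $w:=-\Psi_n''(U_1)=2\W_n/S$ and $\|g\|_w^2:=\int w|g|^2$. We claim that
\begin{equation}\label{eq:cross}
\|\Xi\|_w\le Cn^{-3/4}y_1^2\|\Omega\|_w.
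\end{equation}
Write $w=\rho/I(U_1)$, where $\rho$ is a constant multiple of $\W_n\cosh d$. By \eqref{eq:lip} and \eqref{eq:Wb},
$$
\rho(x')\le C\sqrt n(1+|x-x'|/y_1)^4\rho(x).
$$
Let $a>1$ and $T_{ay_1}=Q*T_{y_1}$. By Jensen's inequality, the fourth moment of $Q$ is at most that of $T_{ay_1}$. Thus $Q*\rho\le C\sqrt n\,a^4\rho$. The concavity of $I$ and Lemma \ref{lem:schwarz} give $Q*I(U_1)\le I(U(\cdot,ay_1))\le a^nI(U_1)$. By the Cauchy--Schwarz inequality,
$$
\|Q*\Omega\|_w^2\le a^n\int\rho\;Q*\frac{|\Omega|^2}{I(U_1)}\le C\sqrt n\,a^{n+4}\|\Omega\|_w^2.
$$
Since $R=y_1^2\int_1^\infty T_{ay_1}a^{1-n}\,da$, this proves \eqref{eq:cross}.

For the quadratic part of $\F_n$, we apply Plancherel's theorem to \eqref{eq:B}. We have $\widehat R=-y^2\Theta'(r)/r$ with $r=y|\xi|$, and $|\widehat{\operatorname{div}\Xi}|=|\xi||\widehat\Xi|$. Using \eqref{eq:stab} and \eqref{eq:cross}, we find
\begin{equation}\label{eq:stab2}
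(1-Cn^{-3/4})\|\Omega\|_w^2+2\langle\Omega,A_n(\Lambda)\Omega\rangle\le0,
\end{equation}
where
$$
A_n(\lambda):=\int_1^\infty vk_n(v)\frac{\chi(\sqrt{nv\lambda})}{\Theta(\sqrt{n\lambda})^2}\,dv,\qquad\chi(r):=\Theta^2+\Theta'^2+\frac{2\Theta\Theta'}r.
$$
The equation $\Theta''-\frac{n-1}r\Theta'=\Theta$ shows that $\Theta'^2-\Theta^2$ increases to $0$, so $|\Theta'|\le\Theta$. It also gives $r(\Theta^2+\Theta'^2)=(r\Theta\Theta'-\frac n2\Theta^2)'$. Hence
$$
\int_r^\infty|\chi(r')|r'\,dr'\le(n+r)\Theta(r)^2.
$$
With \eqref{eq:kb}, this gives $|A_n(\lambda)|\le C(\lambda^{-1}+\lambda^{-1/2})$ and controls the tail of the integral defining $A_n$. Since $\Theta(\sqrt{n\lambda})\to e^{-\lambda/2}$ and $\Theta'(\sqrt{n\lambda})\to0$, we get $A_n=A+o(1)$ locally uniformly on $(0,\infty)$. By Lemma \ref{lem:num}(iii), there is therefore an absolute $\eta\in(0,1)$ such that, for large $n$ and every $j\ge1$,
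$$
A_n(\lambda)\ge-\varkappa+0.01-C\eta^{j-1}\lambda^{-j}\qquad(\lambda>0).
$$

By \eqref{eq:W} and Lemma \ref{lem:W}, $w\ge2\varkappa-0.01$. For $z\ge1$, we have $F(-z)\ge cS(2z)\ge cS(z)^4$ and $(1+z)S\le CS^{1/2}$. Thus $1/w\le CU_1^{1/8}$ everywhere, and $\|1/w\|_{n/(2j)}\le C\omega_n^{2j/n}$ if $n\ge16j$. H\"older's inequality and \eqref{eq:hls} give
$$
\langle\Omega,\Lambda^{-j}\Omega\rangle\le C\|\Omega\|_w^2
$$
for $n$ large depending on $j$, with $C$ independent of $j$. The left side of \eqref{eq:stab2} is consequently at least
$$
\Big[1-Cn^{-3/4}-\frac{2\varkappa-0.02}{2\varkappa-0.01}-C\eta^{j-1}\Big]\|\Omega\|_w^2.
$$
The bracket is positive if we take first $j$ and then $n$ large. So $\Omega=0$ and $U_1$ is radial. Since $\Theta>0$, $f$ is radial as well.
\end{proof}

\section{The Sharp Inequality for the Relaxed Functional}\label{sec:3}

\begin{theorem}\label{thm:F}
There is $n_0$ such that $\F_n(f)\ge0$ for all $n\ge n_0$, all $\sigma\in(0,1)$, and all compactly supported $f\in\mathcal A$ with $\|f\|_1\le\omega_n$.
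\end{theorem}

We first explain how this implies the main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t<1$. If $E$ is bounded and smooth, we scale it so that $|E|=\omega_n$. Then \eqref{eq:def} follows from Proposition \ref{prop:relax} and Theorem \ref{thm:F}. For general $E$, the density of $C_{\rm c}^\infty$ in $W^{t,1}$, the coarea formula and Sard's theorem give bounded smooth sets $E_j\to E$ in measure with $\limsup P_t(E_j)\le P_t(E)$. Fatou's lemma then gives \eqref{eq:def}. The case $t=1$ follows from $(1-t)P_t(E)\to\omega_{n-1}P_1(E)$ (see \cite{d}). Since $\delta_t\ge0$,
$$
1+\delta_s\le1+\delta_t\le(1+\delta_t)^{\frac{n-s}{n-t}},
$$
which is \eqref{eq:main}.

Suppose equality holds in \eqref{eq:def} or \eqref{eq:main}. Then $\delta_\sigma(E)$ is constant on $[s,t]$, and hence on $(0,t)$ by analyticity. As $\sigma\to0^+$, we have $\sigma P_\sigma(E)\to n\omega_n|E|$ (see \cite{ms}), so the constant is $0$. By \cite{fs}, $E$ is a ball. The converse is clear.
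\end{proof}

In Subsection \ref{sec:31} we solve the limiting problem. In Subsection \ref{sec:32} we show that radial minimizers converge to its solutions, and in Subsection \ref{sec:33} we prove Theorem \ref{thm:F}.

\subsection{A One-Dimensional Inequality}\label{sec:31}

Let $\sigma\in[0,1]$. Let $\Psi$ be the concave function on $[0,1]$, symmetric about $\frac12$, with $\Psi(0)=0$ and $\Psi'(\mathsf N(-z))=\sqrt{2/\pi}\int_0^z\W$. For measurable $f:\R\to[0,1]$ with $m:=\int fe^x\,dx\in(0,\infty)$, define
$$
u_v(x):=\E f(x+2v+2\sqrt v\,\mathsf Z),
$$
$$
\F_\infty(f):=\int\Psi(u_1)e^x\,dx-\bar k\,m-\int_1^\infty k(v)\int u_v^2e^x\,dx\,dv,
$$
where $\bar k:=2-2p\psi(1+p)$. For $\sigma>0$, one has $\bar k=-\int_1^\infty k$. The first variation of $\F_\infty$ is
$$
J_\infty(x):=\E\Psi'(u_1(x+2+2\mathsf Z))-\bar k-2\int_1^\infty k(v)u_{2v}(x)\,dv.
$$

\begin{proposition}\label{prop:1d}
One has $\F_\infty(f)\ge0$, with equality if and only if $f=\one_{(-\infty,x_0)}$ for some $x_0$. In that case, $(x-x_0)J_\infty(x)>0$ for $x\ne x_0$, and $J_\infty'(x_0)>0$.
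\end{proposition}

The proof compares $\F_\infty$ with a quadratic functional. Let $\Psi_0(u):=\Psi(u)-\varkappa u(1-u)$. By \eqref{eq:W},
\begin{equation}\label{eq:r}
r(z):=\Psi_0'(\mathsf N(-z))=\frac1{\sqrt{2\pi}}\int_0^z\zeta^2\int_0^1M_p\,e^{-b\zeta^2/2}\,db\,d\zeta.
\end{equation}
In particular, $0<r'/r\le3/z$ for $z>0$. Define $\sqrt\pi K:=K_1+K_2-K_3$ on $[0,\infty)$, where
$$
K_1:=\varkappa e^{-(z-1)^2},\qquad K_2:=\frac{r(z)}{\sqrt2}e^{-(z-2)^2/2},\qquad K_3:=-\int_1^\infty\frac{k(v)}{\sqrt v}e^{-(z-v)^2/v}\,dv.
$$

\begin{lemma}\label{lem:K}
One has $K(0)>0$, and $K'(z)<4K(z)$ whenever $K(z)\ge0$.
\end{lemma}

\begin{proof}
First let $z\ge3.5$, and put $a(z):=\int_1^\infty v^{p-2}e^{-(z-v)^2/v}dv$. Then $a'/a$ is the mean of $2-2z/v$ with respect to this integrand. The mean decreases if the weight is replaced by $v^{-2}e^{-v-z^2/v}$ on $(0,\infty)$. In terms of the modified Bessel functions $\mathsf K_j$, this gives
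$$
2\ge\frac{a'}a\ge2-\frac{2\mathsf K_2(2z)}{\mathsf K_1(2z)}=2-\frac{2\mathsf K_0(2z)}{\mathsf K_1(2z)}-\frac2z\ge-\frac2z.
$$
Both $K_1'/K_1=2-2z$ and $K_2'/K_2\le2-z+3/z$ are smaller than $-2/z$. The ratio $K_3/a$ is the mean of the nondecreasing function $-v^{3/2-p}k(v)$, so it is nondecreasing in $z$. Hence $(K/a)'<0$, which proves the assertion for $z\ge3.5$.

For $0\le z\le3.5$, we prove that $4K-K'>0$. Since $K'(0)=2K(0)$, this also gives $K(0)>0$. Let
$$
\mathcal R(z):=\int_1^\infty v^{-2}\Big(2+\frac{2z}v\Big)e^{-(z-v)^2/v}dv=\int_0^1(2+2zw)e^{-(1-zw)^2/w}\,dw.
$$
We apply Lemma \ref{lem:num}(ii) with $\nu$ given by the first integrand. The ratio of the density of $v^{1/2}\nu$ to $v^{-3/2}e^{-(3.5-v)^2/v}$ is decreasing. The latter defines an inverse Gaussian law with mean $3.5$, which gives $(0,1)$ probability at most $3.5\pi^{-1/2}e^{-6.25}<0.004$. So the mean of $\log v$ with respect to $v^{1/2}\nu$ is at most $\log(3.5/0.996)<1.26$. Therefore
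\begin{equation}\label{eq:4K}
\sqrt\pi(4K-K')\ge\mathsf A+\frac{(z-1)(z+3)}zK_2-e^{-0.9p-6p^2}\mathcal R,\qquad\mathsf A:=1.56(1+z)e^{-(z-1)^2}.
\end{equation}

Suppose $z\le1$. Since $M_p\le h_p\le2.04+\log\frac1b$, we have $K_2\le0.29z^3e^{-(z-2)^2/2}$. So the middle term in \eqref{eq:4K} is at least $-0.11e^{-(z-1)^2}$. Using $e^{-x}\le1/(1+x)$, we also get
$$
e^{(z-1)^2}\mathcal R\le2(1+z)\int_0^1e^{-(1-w)^2/w}dw\le2(1+z)\int_0^1\frac{w\,dw}{1-w+w^2}<1.21(1+z).
$$
Thus $4K-K'>0$ on $[0,1]$.

Suppose $1\le z\le3.5$. The measure $(0.78+\frac12\log\frac1b)\,db$ on $(0,1)$ has mass $1.28$. With respect to it, $b$ has mean less than $0.403$, and $l\le\log\frac1b-\frac{1-b}2$ has mean less than $1.1$. By \eqref{eq:r}, Lemma \ref{lem:num}(i) and Jensen's inequality,
$$
K_2\ge0.12\,z^3e^{-0.121z^2-(z-2)^2/2-2.25p}.
$$
Since $e^{-0.9p-6p^2}\le\min\{1,1.08e^{-2.25p}\}$, it suffices to prove that
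\begin{equation}\label{eq:ABR}
\mathsf A+\mathsf B>\mathcal R,\qquad\mathsf B:=0.111(z-1)(z+3)z^2e^{-0.121z^2-(z-2)^2/2}.
\end{equation}
For $z\le1.5$, the substitution $x=zw$ gives
$$
\mathcal R\le\frac2z\int_0^z\frac{x(1+x)\,dx}{1-x+x^2}=2+\frac2z\log(1-z+z^2)\le2z\le3<\mathsf A.
$$
For larger $z$, substitute $\zeta=(v-z)/\sqrt v$. Then $v^{-1/2}=(\sqrt{\zeta^2+4z}-\zeta)/(2z)$ and $\mathcal R=4\int_{1-z}^\infty v^{-3/2}e^{-\zeta^2}d\zeta$. We obtain the two bounds
\begin{align*}
\mathcal R&\le4\Big[\int_{1-z}^\infty\frac{d\zeta}{v^2}\int_\R\frac{e^{-2\zeta^2}}v\,d\zeta\Big]^{\frac12}=4\Big[\sqrt{\frac\pi2}\Big(\frac15+\frac{43}{120z}+\frac1{24z^2}\Big)\Big]^{\frac12}=:\mathcal R_1,\\
\mathcal R&\le4\int_\R\frac{(\zeta^2+z)\sqrt{\zeta^2+4z}}{2z^3}e^{-\zeta^2}d\zeta\le\frac{4\sqrt\pi}{z^{3/2}}\Big(1+\frac9{16z}+\frac3{32z^2}\Big)=:\mathcal R_2.
\end{align*}
Both bounds are log-convex in $z$. On the other hand, for $\vartheta\in[0,1)$, the sum $\mathsf A+\mathsf B$ dominates the log-concave function $\mathsf G_\vartheta:=(\mathsf A/\vartheta)^\vartheta(\mathsf B/(1-\vartheta))^{1-\vartheta}$, where $\mathsf G_0:=\mathsf B$. So it is enough to compare values at the endpoints of the following intervals:
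$$
\begin{array}{c|c|c}
\text{interval}&\text{at the two endpoints}&\text{at the two endpoints}\\\hline
{[1.5,\,2]}&\mathsf G_{3/4}>3.16,\ 2.85&\mathcal R_1<3.03,\ 2.80\\
{[2,\,2.5]}&\mathsf G_{3/8}>2.88,\ 2.70&\mathcal R_1<2.80,\ 2.65\\
{[2.5,\,3.5]}&\mathsf G_0>2.36,\ 1.62&\mathcal R_2<2.23,\ 1.27
\end{array}
$$
This proves \eqref{eq:ABR}, and hence the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:1d}]
For $f=\one_{(-\infty,0)}$, Gaussian integration gives
$$
\int u_v(1-u_v)e^xdx=\operatorname{erf}\sqrt v,\qquad\int\Psi(u_1)e^xdx=\sqrt{2/\pi}\;\E\int_0^{2+\mathsf Z}\W.
$$
If $0<\sigma<1$, the last expression equals $\int_0^1k\operatorname{erf}\sqrt v\,dv$ by \eqref{eq:W2}. Thus
$$
\F_\infty(f)=\int_0^\infty k\operatorname{erf}\sqrt v\,dv=\D\Big[\frac\sigma{\Gamma(p)}\int_0^\infty v^{p-\frac32}\operatorname{erf}\sqrt v\,dv\Big]=\D\Big[\frac2{\sqrt\pi}\Big]=0.
$$
By translation and continuity, $\F_\infty$ vanishes on all half-lines for all $\sigma\in[0,1]$.

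For general $f$, write $a\oplus a':=a(1-a')+a'(1-a)$. This operation satisfies the triangle inequality on $[0,1]$. For $z>0$, put
$$
G(z):=\int[f(x)\oplus f(x+4z)]e^x\,dx,\qquad G_0(z):=1-e^{-4z}.
$$
Then $G-mG_0=2\int f(x+4z)(1-f(x))e^xdx\in[0,2me^{-4z}]$.

For any $g:\R\to[0,1]$ with $u:=\E g(\mathsf Z)$, we have $\int_0^\infty[g(z)\oplus g(-z)]\varphi\,dz\le\min\{u,1-u\}$. Since $r$ is positive and increasing, the bathtub principle gives
$$
\Psi_0(u)\ge\int_0^\infty r(z)[g(z)\oplus g(-z)]\varphi(z)\,dz,
$$
with equality for indicators of half-lines. Taking $g(z)=f(x+2+2z)$ and integrating, we obtain the first of the relations
\begin{align*}
\int\Psi_0(u_1)e^xdx&\ge\int_0^\infty r(z)\varphi(z-2)G(z)\,dz,\\
\int u_v(1-u_v)e^xdx&=\int_0^\infty\frac{e^{-(z-v)^2/v}}{\sqrt{\pi v}}G(z)\,dz.
\end{align*}
The second follows from $\int u_v^2e^xdx=\int fu_{2v}e^xdx$. Subtracting the corresponding equalities for the half-line of mass $m$, we arrive at
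\begin{equation}\label{eq:Q}
\F_\infty(f)\ge\int_0^\infty K(G-mG_0)\,dz=2\int_0^\infty K(z)\int f(x+4z)(1-f(x))e^x\,dx\,dz.
\end{equation}
If $\sigma=0$, then $K>0$, and the inequality and its equality case follow.

Let $\sigma>0$. Then $k$ is integrable on $(1,\infty)$, and the half-line case gives $\int_0^\infty KG_0=0$. By Lemma \ref{lem:K}, there is $z_0>0$ such that $e^{-4z}K$ decreases strictly to $0$ on $[0,z_0]$, and $K<0$ on $(z_0,\infty)$. The triangle inequality gives $G(z)\le G(a)+e^{-4a}G(z-a)$ for $0<a<z$. Multiplying by $e^{4a}-1$ and integrating in $a$, we find
$$
\frac{G(z)}{G_0(z)}\le\overline G(z):=\frac{\int_0^ze^{4a}G(a)\,da}{\int_0^ze^{4a}G_0(a)\,da}.
$$
In particular, $\overline G$ is nonincreasing. On $(0,z_0)$, the kernel $K$ is a positive mixture of the functions $e^{4z}\one_{(0,a)}(z)$ with $a<z_0$. Hence
$$
\int_0^{z_0}KG\ge\overline G(z_0)\int_0^{z_0}KG_0,\qquad\int_{z_0}^\infty KG\ge\overline G(z_0)\int_{z_0}^\infty KG_0.
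$$
Adding these gives $\F_\infty(f)\ge0$. Equality forces $G/G_0$ to be constant, and thus equal to its limit $m$. Then $f(x')(1-f(x))=0$ for almost all $x<x'$, so $f$ is the indicator of a half-line.

Finally, let $f=\one_{(-\infty,0)}$. Apply \eqref{eq:Q} to small one-sided perturbations of $f$ and use the concavity of $\Psi$. For $z>0$, this gives
$$
-J_\infty(-4z)\ge2\int_0^zK(a)\,da,\qquad J_\infty(4z)\ge2\int_0^zK(a)e^{-4a}\,da.
$$
Both right sides are positive. This is clear if $\sigma=0$ or $z\le z_0$. Otherwise they exceed their values at $z=\infty$, and these are positive because $\int KG_0=0$ while $1/G_0$ and $e^{-4a}/G_0$ are decreasing. Since $K(0)>0$, we also get $J_\infty'(0)>0$.
\end{proof}

\subsection{Asymptotics of Radial Minimizers}\label{sec:32}

From now on, points of $\R^n$ are denoted by $\mathbf x$. Radial functions are regarded as functions of $x:=n\log|\mathbf x|$, so that Lebesgue measure becomes $\omega_ne^x\,dx$.

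\begin{proposition}\label{prop:lim}
Along a sequence $n\to\infty$, let $f_n$ be the minimizers of Proposition \ref{prop:sym} with orders $\sigma_n$, masses $m_n\in[\omega_n/2,\omega_n]$, and $\varepsilon_n\le1/n$. Assume that $\F_n(f_n)\le0$. Then, along a subsequence, the multipliers $\tau_n$ tend to $0$ and
$$
f_n=\one_{B_{r_1}}-g_n,\qquad0\le g_n\le\one_{B_{r_2}},
$$
where $r_1=1+O(1/n)$ and $n(r_1-r_2)\to\infty$.
\end{proposition}

We need two observations. First, if $g\ge0$ is radial and $|\nabla g|\le Cn$, then $g\ge g(\mathbf x)/2$ on the shell with inner radius $|\mathbf x|$ and thickness $cg(\mathbf x)/n$. Thus
\begin{equation}\label{eq:rad}
g(\mathbf x)^3|\mathbf x|^{n-1}\le C\|g\|_2^2/\omega_n.
\end{equation}
By \eqref{eq:dT}, this applies to $U_v$ and $T^v*U_v$ for $v\ge1$.

Second, let $\rho(\mathbf x):=(|\mathbf x|^2+y_1^2)^{1/2}$. The variable
$$
n\big||\mathbf x+y_1W|-\rho(\mathbf x)\big|\le4\sqrt n\,|W\cdot\mathbf x|/|\mathbf x|+2\sqrt n\,\big||W|^2-1\big|
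$$
has uniformly bounded moments. Moreover, $\Psi_n'(F(z))$ has the sign of $-z$, and its modulus lies between $c\log(1+|z|)$ and $C(1+z^2)$. Let $z(\rho)$ be the value of $z$ at height $y_1$ and radius $\rho(\mathbf x)$. Applying \eqref{eq:lip} along a ray, we obtain, uniformly in $n$ and $\mathbf x$,
\begin{equation}\label{eq:div}
T^1*\Psi_n'(U_1)(\mathbf x)\to\mp\infty\qquad\text{as }z(\rho)\to\pm\infty.
\end{equation}
For the same reason, $\Psi_n'(U_1(\mathbf x+y_1W))$ has bounded moments when $z(\rho)$ is bounded.

\begin{proof}[Proof of Proposition \ref{prop:lim}]
We may assume that $\sigma_n\to\sigma\in[0,1]$, $m_n/\omega_n\to m$, and $f_n\to f$ weak-$*$ in $L^\infty(\R)$. For fixed $x$ and $v$, the variable $n\log|\mathbf x+y_1\sqrt v\,W|$ converges in law to $x+2v+2\sqrt v\,\mathsf Z$. The corresponding operators are symmetric and preserve the measure $e^xdx$. By Scheff\'e's lemma, they converge in $L^1(e^xdx)$ on test functions. Hence $U_v\to u_v$ weakly, and also locally uniformly by \eqref{eq:dT}.

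By \eqref{eq:kb} and \eqref{eq:L2}, $\int\Psi_n(U_1)\le C\omega_n$. By \eqref{eq:rad}, $U_v\to0$ as $x\to\infty$, uniformly in $n$. Also, $\Psi_n(u)/u\to\infty$ as $u\to0$, uniformly in $n$. So no mass of $U_1$ escapes, and $\int fe^xdx=\int u_1e^xdx=m$. Fatou's lemma and dominated convergence give $\F_\infty(f)\le0$. By Proposition \ref{prop:1d}, $f=\one_{(-\infty,x_0)}$.

By \eqref{eq:rad} and \eqref{eq:L2},
\begin{equation}\label{eq:TT}
T^v*U_v(\mathbf x)\le C(v|\mathbf x|^{n-1})^{-1/3}.
\end{equation}
Together with the moment bounds above, this gives $J_n\to J_\infty$ pointwise. The same moment bounds, \eqref{eq:dT} and \eqref{eq:kb} show that $J_n$ is bounded in $C^2_{\rm loc}(\R)$. So the convergence holds in $C^1_{\rm loc}(\R)$.

Since $J_\infty(x_0)=0$ and $f_n\to\one_{(-\infty,x_0)}$, we must have $\tau_n\to0$. By the last assertion of Proposition \ref{prop:1d}, on any fixed large interval $J_n-\tau_n$ eventually has exactly one zero $x_n$, and $x_n\to x_0$. On that interval, $f_n=\one_{(-\infty,x_n)}$. Finally, \eqref{eq:div} and \eqref{eq:TT} give $J_n>1$, and hence $f_n=0$, for $x\ge C$. The proposition follows with $r_1:=e^{x_n/n}$.
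\end{proof}

\subsection{Proof of the Sharp Inequality for the Relaxed Functional}\label{sec:33}

\begin{proof}[Proof of Theorem \ref{thm:F}]
Let $\beta_n$ be the infimum of $\F_n(f)/\|f\|_1$ over the functions in the statement. It is finite because $k_n\in L^1(1,\infty)$. Suppose that $\beta_n<0$ for a sequence $n\to\infty$ and some orders $\sigma_n$.

Replace a function by a sum of distant translates of itself. Since $\Psi_n$ is subadditive, the quotient increases by an arbitrarily small amount at most. We can therefore find a compactly supported function of mass $m_n\in[\omega_n/2,\omega_n]$ whose quotient is less than $\beta_n/2$. For sufficiently small $\varepsilon_n$, the minimizer $f_n$ of Proposition \ref{prop:sym} satisfies
\begin{equation}\label{eq:contra}
\F_n(f_n)<\beta_nm_n/2.
\end{equation}
Write $f_n=\one_{B_{r_1}}-g$ as in Proposition \ref{prop:lim}. By \eqref{eq:Fball}, $g\ne0$. Take $r_2$ minimal and put $L:=n(r_1-r_2)$. Then $L\to\infty$ and $L\le2n$.

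For $\mathbf x\in B_{r_1}$, the function $q_v(\mathbf x):=\mathbb P(\mathbf x+y_1\sqrt v\,\widetilde W\notin B_{r_1})$ is nondecreasing in $v$. Integration by parts and \eqref{eq:kb} give
\begin{equation}\label{eq:gain}
-\int_1^\infty k_nq_v\,dv=\bar k_n(1)q_1+\int_1^\infty\bar k_n\,dq_v\ge L^{-1/2}q_L\ge0.
\end{equation}
Let $a:=T^1*g$ and $a':=1-T^1*\one_{B_{r_1}}$, so that $1-U_1=a+a'$. By Lemma \ref{lem:schwarz},
\begin{equation}\label{eq:aa}
a\le F(-\zeta_2),\qquad a'=F(\zeta_1),\qquad\text{where }\zeta_i:=\frac{n(|\mathbf x|^2-r_i^2)+4}{4r_i}.
\end{equation}

We first claim that
\begin{equation}\label{eq:dens}
r_2\ge c\qquad\text{and}\qquad\|g\|_1\ge c|B_{r_2}|.
\end{equation}
Let $|\mathbf x|=r_2$. Since $r_2$ is minimal, $J_n(\mathbf x)\ge\tau_n$. We have $T^v*U_v=1-q_v-T^v*T^v*g$, and
$$
T^v*T^v*g(\mathbf x)\le\mathbb P\big(2r_2\widetilde W_1\le-y_1\sqrt v\,|\widetilde W|^2\big)\le C/v
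$$
by Chebyshev's inequality. Hence \eqref{eq:J}, \eqref{eq:kb} and \eqref{eq:gain} give $T^1*\Psi_n'(U_1)(\mathbf x)\ge-C$. By \eqref{eq:div}, $a+a'\ge c$ at the radius $\rho=(r_2^2+y_1^2)^{1/2}$. At this radius, \eqref{eq:aa} gives $a'\to0$ and $a\le F(-2/r_2)$. Thus $a\ge c$ there, and $r_2\ge c$. Applying \eqref{eq:rad} to $a$, and using $\|a\|_2^2\le\|g\|_1$, we obtain \eqref{eq:dens}.

We now separate the hole from the ball. By the symmetry of $\Psi_n$,
\begin{equation}\label{eq:split}
\F_n(f_n)=\F_n(\one_{B_{r_1}})+\F_n(g)+\mathrm I-\mathrm{II},
\end{equation}
where
$$
\mathrm I:=-2\int g\int_1^\infty k_nq_v\,dv\,d\mathbf x,\qquad\mathrm{II}:=\int[\Psi_n(a)+\Psi_n(a')-\Psi_n(a+a')]\,d\mathbf x.
$$
By \eqref{eq:dens}, at least half of the mass of $g$ lies in $\{|\mathbf x|\ge r_2-C/n\}$. There we have $r_1^2-|\mathbf x|^2\le Ly_1^2$, and so $q_L\ge\mathbb P(\widetilde W_1\ge0,\ |\widetilde W|\ge1)\ge\frac13$. Thus \eqref{eq:gain} gives
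$$
\mathrm I\ge cL^{-1/2}|B_{r_2}|.
$$

By symmetry and subadditivity, the integrand of $\mathrm{II}$ is at most $2\min\{\Psi_n(a),\Psi_n(a')\}$. On the sphere where $\zeta_2=L/4$, we have $\zeta_1=-L/4$. Hence \eqref{eq:aa} bounds the integrand by $2\Psi_n(F(-\max\{\zeta_2,L/4\}))$. For $\zeta\ge L/4$, \eqref{eq:psi'}, \eqref{eq:Wb} and $r_2\ge c$ give
$$
\Psi_n(F(-\zeta))\le C\Big(1+\frac{\zeta^2}n\Big)^{-\frac{2n}5},\qquad\frac{|\{\zeta_2\le\zeta\}|}{|B_{r_2}|}\le\Big(1+\frac{4\zeta}{nr_2}\Big)^{\frac n2}\le\Big(1+\frac{\zeta^2}n\Big)^{\frac n3}.
$$
By the layer-cake formula,
$$
\mathrm{II}\le C|B_{r_2}|\Big(1+\frac{L^2}{16n}\Big)^{-\frac n{15}}\le CL^{-2}|B_{r_2}|.
$$

Finally, $r_1^n\le1+r_2^n$, so $\F_n(\one_{B_{r_1}})\ge-C|B_{r_2}|/n$ by \eqref{eq:Fball}. Also, $\|g\|_1\le|B_{r_2}|\le m_n/2$ for large $n$, so $\F_n(g)\ge\beta_n\|g\|_1\ge\beta_nm_n/2$. Since $L\to\infty$ and $L\le2n$, \eqref{eq:split} yields, for large $n$,
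$$
\F_n(f_n)\ge\frac{\beta_nm_n}2+|B_{r_2}|\big(cL^{-1/2}-CL^{-2}-Cn^{-1}\big)>\frac{\beta_nm_n}2.
$$
This contradicts \eqref{eq:contra}, and Theorem \ref{thm:F} is proved.
\end{proof}

\end{document}
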